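\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{chunk}[thm]{\hspace*{-1.065ex}\bf}
\newtheorem{eg}[thm]{Example}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{thm}

\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bL}{\mathbf L}
\newcommand{\lten}{\otimes^{\mathbf L}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
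\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\db}{\mathsf D^b}

\begin{document}

\title[The dimension inequality and intersection multiplicities]{On the dimension inequality and intersection multiplicities\\ over graded complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dimension inequality and the positivity of intersection multiplicities for two modules of finite projective dimension. The ring is a graded complete intersection, localized or completed at its vertex. The modules need not be graded, but their tangent cones are assumed to meet only at the vertex. For such pairs we prove positivity over hypersurfaces, with a B\'ezout formula in the standard graded case. Passing to an intermediate hypersurface, we then obtain $\dim M+\dim N\le \dim R+c-2$ in codimension $c\ge 2$. This gives the dimension inequality in codimension two. Examples show that both theorems are optimal.
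\end{abstract}

\maketitle

\section{Introduction}

All rings in this paper are commutative and Noetherian, modules are finitely generated, and $k$ is an arbitrary field. If $M$ and $N$ are modules over a local ring $(R,\fm)$ with $\pd_R M<\infty$ and $\len(M\otimes_RN)<\infty$, their intersection multiplicity is
\[
\chi^R(M,N)=\sum_{l\ge0}(-1)^l\len\Tor^R_l(M,N).
\]
The Hilbert--Samuel multiplicity of $M$ is denoted by $e(M)$.

Serre's results \cite{Se} on regular local rings led Peskine and Szpiro \cite{PS1,PS2} to ask how much survives when regularity is replaced by finiteness of projective dimension. We consider the version in which this hypothesis is placed on both modules.

\begin{conj}\label{conj}
Let $R$ be a local ring, and let $M$ and $N$ be nonzero $R$-modules of finite projective dimension with $\len(M\otimes_RN)<\infty$.
\begin{enumerate}[\rm(i)]
\item (Dimension inequality) $\dim M+\dim N\le\dim R$.
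\item (Positivity) If $\dim M+\dim N=\dim R$, then $\chi^R(M,N)>0$.
\end{enumerate}
\end{conj}

Peskine and Szpiro \cite{PS2} proved both statements for graded modules over standard graded algebras. Hochster \cite{Ho} proved (i) over hypersurfaces containing a field. Applied to an intermediate hypersurface, his theorem gives
\[
\dim M+\dim N\le\dim R+c-1
\]
over a complete intersection of codimension $c\geq 1$ containing a field. Over any complete intersection, Roberts \cite{Ro} and Gillet and Soul\'e \cite{GS} showed that $\chi^R(M,N)=0$ if $\dim M+\dim N<\dim R$.

The proof in \cite{PS2} uses Hilbert series, so it needs a grading on the modules. Ungraded modules can behave very differently, even when the ring and the supports are homogeneous. The standard illustration is due to Dutta, Hochster and McLaughlin \cite{DHM}: over a three-dimensional quadric cone there is a module of finite length and finite projective dimension whose intersection multiplicity with a plane is $-1$. Our aim is to decide Conjecture \ref{conj} for ungraded modules with homogeneous supports and, more generally, for transversal pairs in the following sense.

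Let $S=k[x_1,\dots,x_n]$, where each $x_l$ has positive degree, and let $A=S/(f_1,\dots,f_c)$ for a regular sequence of forms of positive degree. By a \emph{graded complete intersection of codimension $c$} we mean the localization $R$ of $A$ at the irrelevant ideal, or its completion. If $c=1$, we call $R$ a \emph{graded hypersurface}. If each $x_l$ has degree one, we call $R$ \emph{standard}. The \emph{tangent cone} of an $R$-module $M$ is the closed subset of $\Spec A$ defined by the lowest degree forms of the elements of $\ann M$. Two nonzero modules are \emph{transversal} if their tangent cones meet only at the vertex. This implies $\len(M\otimes_RN)<\infty$, and the converse holds if both supports are defined by homogeneous ideals.

Our first result proves positivity for these pairs over hypersurfaces.

\begin{thm}\label{thmA}
Let $R$ be a graded hypersurface, and let $M$ and $N$ be transversal $R$-modules of finite projective dimension with $\dim M+\dim N=\dim R$. Then $\chi^R(M,N)>0$. If $R$ is standard, then
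\[
\chi^R(M,N)=\frac{e(M)\,e(N)}{e(R)}.
\]
\end{thm}

For regular $R$ the formula is classical; see Tennison \cite{Te} and Fulton \cite[\S12.4]{Fu}. As in \cite{Fu}, we compute on the blow-up of the vertex. The difficulty here is that the exceptional divisor may have arbitrary hypersurface singularities, so its cycles cannot be intersected. In Section 2 we attach to each module a complex on this divisor which is perfect away from the tangent cone of the module. This is enough to define the product we need. The outcome, Theorem \ref{formula}, also allows the tangent cones to share finitely many lines outside the singular locus.

In Section 3 we regard modules over a complete intersection as modules over a hypersurface. Theorem \ref{thmA} then improves Hochster's bound by one.

\begin{thm}\label{thmB}
Let $R$ be a graded complete intersection of codimension $c\ge2$, and let $M$ and $N$ be transversal $R$-modules of finite projective dimension. Then
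\[
\dim M+\dim N\le\dim R+c-2.
\]
In particular, Conjecture \ref{conj}(i) holds for $M$ and $N$ if $c=2$.
\end{thm}

Both theorems are proved after \ref{weights}. Section 4 shows that the bound in Theorem \ref{thmB} is attained for every $c\ge2$, and that Theorem \ref{thmA} does not extend to codimension two. Thus, for transversal pairs over graded complete intersections, one is the largest codimension up to which positivity always holds, and two is the largest for the dimension inequality.

The examples serve to delimit the theorems. They also violate Conjecture \ref{conj} as stated, but we claim no priority for that consequence. We do not settle the dimension inequality for arbitrary pairs in codimension two: our proof needs both the grading of the ring and a condition on the tangent cones. See Question \ref{open}.

\section{An intersection formula over standard graded hypersurfaces}

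In this section $R$ is a standard graded hypersurface, obtained from $A=S/(f)$ with $\deg f=\delta$. So $\dim R=n-1$ and $e(R)=\delta$. For a scheme $V$, we write $\db(V)$ for its bounded derived category of coherent sheaves. We begin with the facts about the blow-up that will be needed.

\begin{chunk}\label{blowup}
Let $j\colon X=\Proj A\to\bP=\bP^{n-1}_k$ be the inclusion, and let $\pi\colon Y\to\Spec R$ be the blow-up of $\fm$. The blow-up of the vertex of $\Spec A$ is the line bundle $\Spec_X\big(\bigoplus_{l\ge0}\cO_X(l)\big)$, and $Y$ is its base change along the flat map $A\to R$. Hence there is a flat affine morphism $p\colon Y\to X$, and the exceptional divisor is a section $i\colon X\to Y$ of $p$. We identify $X$ with $i(X)$. Its ideal is $\cO_Y(1)=p^*\cO_X(1)$, and we write
\[
s\colon\cO_Y(1)\to\cO_Y
\]
for the inclusion. As $\pi$ is proper and $R$ is local, every point of $Y$ specializes to a point of $X$.

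For a complex in $\db(X)$ or $\db(\bP)$, and for a complex in $\db(Y)$ with cohomology supported on $X$, we denote by $\chi(-)$ the Euler characteristic of its hypercohomology over $k$.
\end{chunk}

\begin{chunk}\label{strict}
Let $M$ be a nonzero $R$-module. Let $M^\sharp$ be the sheaf on $Y$ defined by $\bigoplus_{l\ge0}\fm^lM$, and let $\ol M$ be the sheaf on $X$ defined by $\gr_\fm M$. The following properties are standard.
\begin{enumerate}[\rm(i)]
\item The natural surjection $\pi^*M\to M^\sharp$ is an isomorphism off $X$.
\item Multiplication by $s$ is injective on $M^\sharp$, and $\bL i^*M^\sharp=\ol M$.
\item $\mathbf R\Gamma(Y,M^\sharp(t))=\fm^tM$ for $t\gg0$.
\item If $\dim M>0$, then $\ol M$ has dimension $\dim M-1$ and degree $e(M)$.
\item $\Supp\ol M$ is the projectivized tangent cone of $M$. Indeed, $\bigoplus_l\fm^lM$ is a faithful module over the Rees algebra of $R/\ann M$.
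\end{enumerate}
\end{chunk}

\begin{chunk}\label{torsion}
Let $V$ be a separated Noetherian scheme of finite dimension and let $W\subseteq V$ be closed. A complex in $\db(V)$ whose cohomology is supported on $W$ is isomorphic to a bounded complex of coherent sheaves supported on $W$; see \cite[Lemma 2.1]{Or}.
\end{chunk}

\begin{chunk}\label{charseq}
Let $\cT$ be a coherent sheaf on $Y$ supported on $X$. Then $T=p_*\cT$ is coherent on $X$, and $s$ induces a map $\nu\colon T(1)\to T$. This map is nilpotent, in the sense that the iterate $\nu^m\colon T(m)\to T$ is zero for some $m$. There is an exact sequence, natural in $\cT$,
\[
0\longrightarrow p^*T(1)\xrightarrow{\ s-p^*\nu\ }p^*T\longrightarrow\cT\longrightarrow0.
\]
To see this, take an affine open $\Spec C\subseteq X$ on which $\cO_X(1)$ is trivial. Its inverse image is $\Spec C'$, where $C'$ is flat over $C[s]$ and $C'/s^mC'=C[s]/(s^m)$ for all $m$. The displayed sequence is obtained by tensoring the characteristic sequence $0\to T[s]\to T[s]\to T\to0$ with $C'$.
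\end{chunk}

The next lemma says that a nilpotent perturbation of $s$ does not change its index. The proof is the usual additivity argument for Herbrand quotients.

\begin{lem}\label{herbrand}
Let $\cH\in\db(Y)$ and let $\nu\colon\cH(1)\to\cH$ be nilpotent. Then the cones of $s-\nu$ and of $s$ have cohomology supported on $X$, and their Euler characteristics are equal.
\end{lem}

\begin{proof}
Off $X$, the map $s$ is invertible and $s^{-1}\nu$ is nilpotent. This gives the first assertion. For the second, the long exact sequence of cohomology sheaves reduces us to the case where $\cH$ is a sheaf. We must then show that
\[
\chi(\coker(s-\nu))-\chi(\ker(s-\nu))=\chi(\coker s)-\chi(\ker s).
\]
By the snake lemma, both sides are additive on short exact sequences compatible with $\nu$. The images of the iterates of $\nu$ form a finite filtration of $\cH$, and $\nu$ is zero on each factor. The equality follows.
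\end{proof}

\begin{chunk}\label{defF}
Let $M$ be a nonzero $R$-module with $\pd_RM<\infty$. Then $\bL\pi^*M$ is represented by a bounded complex of free $\cO_Y$-modules. Define $\cF_M\in\db(Y)$ by the exact triangle
\begin{equation}\label{triangle}
\cF_M\longrightarrow\bL\pi^*M\longrightarrow M^\sharp\longrightarrow\cF_M[1].
\end{equation}
By \ref{strict}(i), the cohomology of $\cF_M$ is supported on $X$. Therefore
\[
F_M=\mathbf Rp_*\cF_M
\]
belongs to $\db(X)$. We also set $U_M=X\smallsetminus(\Supp\ol M\cap\Sing X)$, where $\Sing X$ is the nonregular locus of $X$.

Let $\rho(M)$ be the alternating sum of the Betti numbers of $M$. At each minimal prime of $R$, the module $M$ is free of rank $\rho(M)$. Hence $\rho(M)=0$ if and only if $\dim M<\dim R$.
\end{chunk}

\begin{lem}\label{propF}
Let $M$ be a nonzero $R$-module with $\pd_RM<\infty$.
\begin{enumerate}[\rm(i)]
\item The complex $F_M$ is perfect on $U_M$.
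\item There are exact triangles in $\db(X)$
\[
F_M(1)\to F_M\to\bL i^*\cF_M\to\qquad\text{and}\qquad\bL i^*\cF_M\to\bL i^*\bL\pi^*M\to\ol M\to.
\]
Here $\bL i^*\bL\pi^*M$ is a bounded complex of free $\cO_X$-modules, with alternating sum of ranks $\rho(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) There is nothing to prove at regular points of $X$, so let $x\in X\smallsetminus\Supp\ol M$. By Nakayama's lemma $M^\sharp_x=0$. Hence $(\cF_M)_x\cong(\bL\pi^*M)_x$ is perfect over $\cO_{Y,x}$. Since $\cF_M$ is supported on $X$, the stalk $(F_M)_x$ is this same complex regarded over $\cO_{X,x}$. As $p$ is flat, it has finite flat dimension over $\cO_{X,x}$. Its cohomology is finitely generated, so it is perfect.

(ii) The complex $i_*\bL i^*\cF_M$ is the cone of $s\colon\cF_M(1)\to\cF_M$. Applying $\mathbf Rp_*$ and using $p\circ i=\mathrm{id}$ gives the first triangle. For the second, apply $\bL i^*$ to \eqref{triangle} and use \ref{strict}(ii).
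\end{proof}

We now express the intersection multiplicity in terms of $F_M$.

\begin{prop}\label{chiF}
Let $M$ and $N$ be nonzero $R$-modules. Assume:
\begin{enumerate}[\rm(i)]
\item $\pd_RM<\infty$ and $\dim M<\dim R$.
\item $\len(M\otimes_RN)<\infty$.
\item $\Supp\ol N\subseteq U_M$.
\end{enumerate}
Then, for $t\gg0$,
\[
\chi^R(M,N)=\chi\big(F_M\lten_X\ol N(t)\big)+\chi\big(M^\sharp\lten_YN^\sharp(t)\big).
\]
\end{prop}

\begin{proof}
Let $y\in\Supp N^\sharp$. Then $y$ specializes to a point $x\in\Supp\ol N\subseteq U_M$. So $p(y)$ specializes to $p(x)=x$, and $p(y)\in U_M$ because $U_M$ is open. By Lemma \ref{propF}(i), $p^*F_M$ is thus perfect on a neighborhood of $\Supp N^\sharp$. It follows that
\[
\cH=p^*F_M\lten_YN^\sharp(t)
\]
belongs to $\db(Y)$.

Represent $\cF_M$ by a bounded complex of coherent sheaves supported on $X$; see \ref{torsion}. Applying \ref{charseq} to each term shows that $\cF_M\lten_YN^\sharp(t)$ is the cone of $s-\nu\colon\cH(1)\to\cH$ for a nilpotent $\nu$. By \ref{strict}(ii), the cone of $s\colon\cH(1)\to\cH$ is $i_*\big(F_M\lten_X\ol N(t)\big)$. Lemma \ref{herbrand} now gives
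\begin{equation}\label{first}
\chi\big(\cF_M\lten_YN^\sharp(t)\big)=\chi\big(F_M\lten_X\ol N(t)\big).
\end{equation}

The complex $\bL\pi^*M\lten_YN^\sharp(t)$ is bounded, and by (ii) its cohomology is supported on $X$. For $t\gg0$, the projection formula and \ref{strict}(iii) give
\begin{equation}\label{second}
\begin{aligned}
\chi\big(\bL\pi^*M\lten_YN^\sharp(t)\big)&=\chi^R(M,\fm^tN)\\
&=\chi^R(M,N)-\rho(M)\len(N/\fm^tN)=\chi^R(M,N).
\end{aligned}
\end{equation}
Finally, tensor \eqref{triangle} with $N^\sharp(t)$. The first two terms are bounded and supported on $X$, hence so is the third. The result follows from \eqref{first} and \eqref{second}.
\end{proof}

Two more standard facts allow us to compare intersections on $X$ with intersections on $\bP$.

\begin{chunk}\label{change}
For $F\in\db(X)$ there is an exact triangle $F(-\delta)[1]\to\bL j^*j_*F\to F\to$. This is the sheaf form of the change of rings sequence used in \cite{Ho}. Suppose $G\in\db(X)$ and $F\lten_XG$ is bounded. Then the projection formula yields
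\[
\chi\big(j_*F\lten_\bP j_*G(t)\big)=\chi\big(F\lten_XG(t)\big)-\chi\big(F\lten_XG(t-\delta)\big).
\]
\end{chunk}

\begin{chunk}\label{K0}
We have $K_0(\bP)=\ZZ[\xi]/(\xi^n)$, where $\xi=1-[\cO_\bP(-1)]$. For $0\le m\le n-1$, the class $\xi^{n-1-m}$ is that of a linear subspace of dimension $m$, so its Hilbert polynomial is $\binom{t+m}{m}$. The class of a sheaf of dimension $m$ and degree $e$ is congruent to $e\,\xi^{n-1-m}$ modulo $\xi^{n-m}$.
\end{chunk}

Here is the main result of the section.

\begin{thm}\label{formula}
Let $R$ be a standard graded hypersurface and let $M$ and $N$ be nonzero $R$-modules. Assume:
\begin{enumerate}[\rm(i)]
\item $\pd_RM<\infty$ and $\pd_RN<\infty$.
\item $\len(M\otimes_RN)<\infty$.
\item The set $\Sigma=\Supp\ol M\cap\Supp\ol N$ is finite and disjoint from $\Sing X$.
\end{enumerate}
Then $\dim M+\dim N\le\dim R$. If equality holds, then
\[
\chi^R(M,N)=\frac{e(M)\,e(N)}{e(R)}+\sum_{x\in\Sigma}[k(x):k]\;\chi^{\cO_{Y,x}}(M^\sharp_x,N^\sharp_x)\ \ge\ \frac{e(M)\,e(N)}{e(R)}.
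\]
\end{thm}

\begin{proof}
Set $a=\dim M$ and $b=\dim N$. Suppose first that $a=\dim R$. Then $\rho(M)>0$ and $\Supp M=\Spec R$, so $N$ has finite length and $\Sigma$ is empty. We have $\chi^R(M,N)=\rho(M)\len N$, $e(M)=\rho(M)e(R)$ and $e(N)=\len N$, so the theorem holds. By symmetry we may now assume $a,b\le n-2$, that is, $\rho(M)=\rho(N)=0$.

Denote the sum over $\Sigma$ in the statement by $\beta$. For $x\in\Sigma$, the ring $\cO_{Y,x}$ is regular, because its quotient $\cO_{X,x}$ by a nonzerodivisor is regular. It contains a field, so $\beta\ge0$ by Serre's nonnegativity theorem \cite[Chapter V]{Se}. By (ii), the supports of $M^\sharp$ and $N^\sharp$ meet exactly in the finite set $\Sigma$. Hence $\chi\big(M^\sharp\lten_YN^\sharp(t)\big)=\beta$ for all $t$.

We compute the polynomial
\[
\psi(t)=\chi\big(j_*F_M\lten_\bP j_*F_N(t)\big)
\]
in two ways, first on $X$ and then on $\bP$.

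By (iii), we have $U_M\cup U_N=X$ and $\Supp\ol N\subseteq U_M$. Lemma \ref{propF}(i) therefore shows that $F_M\lten_XF_N$ and $F_M\lten_X\ol N$ are bounded. Put $\varphi(t)=\chi\big(F_M\lten_XF_N(t)\big)$. Take the two triangles of Lemma \ref{propF}(ii) for $N$ and tensor them with $F_M(t)$. All terms are bounded, and $\rho(N)=0$, so
\[
\varphi(t)-\varphi(t+1)+\chi\big(F_M\lten_X\ol N(t)\big)=0.
\]
By Proposition \ref{chiF}, this says that $\varphi(t+1)-\varphi(t)=\chi^R(M,N)-\beta$ for $t\gg0$. Now \ref{change} gives
\begin{equation}\label{psi}
\psi(t)=\varphi(t)-\varphi(t-\delta)=\delta\,\big(\chi^R(M,N)-\beta\big)\qquad\text{for }t\gg0.
\end{equation}

If $a+b<n-1$, there is nothing to prove. So assume $m=a+b-(n-1)\ge0$. Since $a,b\le n-2$, we have $a,b\ge1$. Lemma \ref{propF}(ii) for $M$ gives the following equality in $K_0(\bP)$:
\[
\xi\cdot[\cO_\bP(1)]\cdot[j_*F_M]=[j_*F_M(1)]-[j_*F_M]=[j_*\ol M].
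\]
By \ref{strict}(iv) and \ref{K0}, the right side is congruent to $e(M)\xi^{n-a}$ modulo $\xi^{n-a+1}$. Also $[\cO_\bP(1)]\equiv1$ modulo $\xi$. The annihilator of $\xi$ is $(\xi^{n-1})$, which lies in $(\xi^{n-a})$ because $a\ge1$. We conclude that
\[
[j_*F_M]\equiv e(M)\,\xi^{n-a-1}\pmod{\xi^{n-a}}.
\]
The same holds for $N$, with $b$ in place of $a$. Multiplying, we find
\[
[j_*F_M]\cdot[j_*F_N]\equiv e(M)e(N)\,\xi^{n-1-m}\pmod{\xi^{n-m}}.
\]
By \ref{K0}, the polynomial $\psi$ has degree $m$ and leading coefficient $e(M)e(N)/m!$. But $\psi$ is constant by \eqref{psi}. Therefore $m=0$ and
\[
e(M)e(N)=\delta\,\big(\chi^R(M,N)-\beta\big).
\]
As $\delta=e(R)$, this completes the proof.
\end{proof}

\begin{rmk}
The standard grading is needed for the formula. Let $R$ be the local ring of $k[x,y,z]/(xy-z^m)$ at the origin, with $m\ge3$, and let $M=R/(x)$ and $N=R/(y)$. The supports of $\gr_\fm M$ and $\gr_\fm N$ are distinct lines. However $\chi^R(M,N)=m$, whereas $e(M)e(N)/e(R)=m^2/2$.
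\end{rmk}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}

It remains to remove the weights and to pass from complete intersections to hypersurfaces. We record these two reductions first.

\begin{chunk}\label{intermediate}
Let $P$ be a local ring and let $R=P/(f_2,\dots,f_c)$ for a $P$-regular sequence, where $c\ge2$. Let $M$ and $N$ be $R$-modules of finite projective dimension with $\len(M\otimes_RN)<\infty$. Then $M$ and $N$ have finite projective dimension over $P$, and $\chi^P(M,N)=0$.

The first claim holds because $\pd_PR<\infty$. For the second, the Koszul resolution of $R$ shows that $\Tor^P_q(R,N)$ is a direct sum of $\binom{c-1}{q}$ copies of $N$. The spectral sequence
\[
\Tor^R_l\big(M,\Tor^P_q(R,N)\big)\Longrightarrow\Tor^P_{l+q}(M,N)
\]
has only finitely many nonzero terms, each of finite length. Hence
\[
\chi^P(M,N)=\sum_{q}(-1)^q\binom{c-1}{q}\chi^R(M,N)=0.
\]
\end{chunk}

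\begin{chunk}\label{weights}
Let $R$ be a graded complete intersection of codimension $c$, and let $w_l=\deg x_l$. Map $S$ to the standard graded ring $S'=k[y_1,\dots,y_n]$ by $x_l\mapsto y_l^{w_l}$. Then $S'$ is free over $S$ of rank $w=w_1\cdots w_n$. The ring $R'=R\otimes_SS'$ is local, and it is a standard graded complete intersection of codimension $c$.

For an $R$-module $M$, put $M'=M\otimes_RR'$. This operation preserves dimension and projective dimension. The map $A\to A\otimes_SS'$ is injective and graded, so it preserves lowest degree forms. Thus the tangent cone of $M'$ lies over that of $M$. Only the vertex lies over the vertex, so transversal pairs remain transversal. Finally, flat base change gives $\chi^{R'}(M',N')=w\cdot\chi^R(M,N)$.
\end{chunk}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $R$ is standard, then transversality says that the set $\Sigma$ in Theorem \ref{formula} is empty; see \ref{strict}(v). That theorem gives the formula. Positivity for arbitrary weights follows from \ref{weights}.
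\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By \ref{weights} we may assume that $R$ is standard. Let $P$ be the graded hypersurface defined by $f_1$, completed if $R$ is. The tangent cones of $M$ and $N$, as subsets of $\Spec S$, are the same over $P$ as over $R$. So $M$ and $N$ are transversal over $P$. By \ref{intermediate}, they have finite projective dimension over $P$ and $\chi^P(M,N)=0$.

Theorem \ref{formula} gives $\dim M+\dim N\le\dim P$. Equality would force $\chi^P(M,N)>0$, by Theorem \ref{thmA}. Therefore
\[
\dim M+\dim N\le\dim P-1=\dim R+c-2.\qedhere
\]
\end{proof}

\begin{rmk}
For standard $R$, the same proof works under a weaker hypothesis than transversality. It suffices that $\len(M\otimes_RN)<\infty$ and that the projectivized tangent cones meet in finitely many regular points of $\Proj\big(S/(f_1)\big)$. One then uses the inequality in Theorem \ref{formula} in place of Theorem \ref{thmA}.
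\end{rmk}

\section{Examples showing that the theorems are optimal}

To test the theorems we need ungraded modules of finite projective dimension with prescribed support. We obtain them from the following result of Thomason and Trobaugh.

\begin{chunk}\label{TT}
(\cite[5.2.2]{TT}) Let $V$ be a Noetherian scheme and let $U\subseteq V$ be open. A perfect complex on $U$ is isomorphic to the restriction of a perfect complex on $V$ if and only if its class lies in the image of $K_0(V)\to K_0(U)$.
\end{chunk}

The method of the next proof, which turns such a complex into a module by means of parameter ideals, is that of Roberts and Srinivas \cite{RS}.

\begin{lem}\label{extend}
Let $B$ be a Gorenstein local ring of dimension $d>0$. Let $Q$ be a $B$-module which has finite projective dimension on the punctured spectrum $U$, and let $u\in B$ be a nonzerodivisor on $Q$. Then there is an exact sequence
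\[
0\to L\to M_1\to Q/uQ\to0
\]
with $\len L<\infty$ and $\pd_BM_1<\infty$.
\end{lem}

\begin{proof}
Set $Q'=Q/uQ$. Fix a system of parameters $z_1,\dots,z_d$ and put $J_l=(z_1^l,\dots,z_d^l)$. The modules $J_l$ and $B/J_l$ have finite projective dimension.

The restriction $Q'|_U$ is perfect and has class zero in $K_0(U)$. By \ref{TT}, there is a perfect $B$-complex $C$ with $C|_U\cong Q'|_U$. We have
\[
\Hom_{\db(U)}(C|_U,Q'|_U)=\varinjlim_l\Hom_{\db(B)}(C\lten_BJ_l,Q').
\]
So, after replacing $C$ by some $C\lten_BJ_l$, the isomorphism extends to a morphism $C\to Q'$. Taking its cone gives a morphism $\alpha\colon Q'\to D$ with the following property:
\begin{center}
$(\ast)$\quad the total homology of $D$ has finite length, and the cone of $\alpha$ is perfect.
\end{center}

If $D=0$, take $M_1=Q'$. Otherwise let $h$ be the lowest degree in which $D$ has homology. By \ref{torsion} and truncation, we may assume that the terms of $D$ have finite length and vanish below degree $h$. Choose a surjection $(B/J_l)^r\to D_h$ and replace $D$ by the cone of the resulting map $(B/J_l)^r[h]\to D$. This preserves $(\ast)$. The new homology lies in degrees from $h+1$ to $\max\{h+1,\sup D\}$. After finitely many such steps we reach $D=L[m]$, where $L$ has finite length and $m\ge1$.

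Suppose $m\ge2$. Since $B$ is Gorenstein, the injective hull of its residue field is an increasing union of copies of the modules $B/J_l$. Hence there is an embedding $L\subseteq E=(B/J_l)^r$ such that $\alpha\in\Ext^m_B(Q',L)$ maps to zero in $\Ext^m_B(Q',E)$. Then $\alpha$ lifts to a morphism $Q'\to(E/L)[m-1]$, which satisfies $(\ast)$ because $E$ is perfect. So we may assume $m=1$. The extension classified by $\alpha$ is then the required sequence.
\end{proof}

Our first example shows that Theorem \ref{thmB} needs finite projective dimension for both modules.

\begin{eg}\label{oneside}
Let $c\ge2$ and $T=k[u_l,v_{lq}\mid 1\le l,q\le c]$. Put $g_q=\sum_lu_lv_{lq}$ for $q=1,\dots,c$. Where some $u_l$ is nonzero, the scheme $V(g_1,\dots,g_c)$ is smooth of dimension $c^2$. The locus $u=0$ also has dimension $c^2$. So $g_1,\dots,g_c$ is a regular sequence, and the local ring $B$ of $T/(g)$ at the origin has dimension $c^2$.

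The ring $B$ is regular at every nonmaximal prime containing $(v)$. We can therefore apply Lemma \ref{extend} to $Q=B/(v)$ and the element $u_c$. This gives an exact sequence
\begin{equation}\label{M1}
0\to L\to M_1\to B/(v,u_c)\to0
\end{equation}
with $\len L<\infty$ and $\pd_BM_1<\infty$. The supports of $M_1$ and $B/(u)$ are linear spaces meeting only at the origin, and
\[
\dim M_1+\dim B/(u)=(c-1)+c^2=\dim B+c-1.
\]
\end{eg}

Combining two copies of this example gives the optimality announced in the introduction.

\begin{prop}\label{sharp}
For every $c\ge2$ there are a standard graded complete intersection $R$ of codimension $c$ and transversal $R$-modules $M$ and $N$ of finite projective dimension such that
\[
\dim M+\dim N=\dim R+c-2\qquad\text{and}\qquad\chi^R(M,N)=0.
\]
\end{prop}

\begin{proof}
Let $T'=k[u',v']$ be a second copy of the ring $T$ of Example \ref{oneside}, with corresponding forms $g'_q$. Set $S=T\otimes_kT'$ and $f_q=g_q+g'_q$. The ideal $(f,g')=(g,g')$ has height $2c$, so $f_1,\dots,f_c$ is a regular sequence. Let $R$ be the local ring of $S/(f)$ at the origin. Then $\dim R=2c^2+c$.

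Each $g'_q$ lies in $(u')$. Hence $R/(u')$ is the local ring of $B[v']$ at the origin. It is flat over $B$ and has dimension $2c^2$. In particular $u'_1,\dots,u'_c$ is $R$-regular. So the module
\[
M=M_1\otimes_BR/(u')
\]
has finite projective dimension over $R/(u')$, and therefore over $R$. By \eqref{M1}, its support is the linear space $V(v,u_c,u')$, of dimension $c^2+c-1$. Define $N$ in the same way, with the roles of $T$ and $T'$ exchanged. Its support is $V(v',u'_c,u)$. The two supports meet only at the origin, and
\[
\dim M+\dim N=2c^2+2c-2=\dim R+c-2.
\]

By \eqref{M1} again, $N$ has a finite filtration whose factors are copies of $R/(u,v',u'_c)$ and $R/(u,v',u')$. Each factor has the form $N_0/u'_cN_0$, where $N_0$ is $R/(u,v')$ or $R/(u,v',u'_1,\dots,u'_{c-1})$. In both cases $u'_c$ is a nonzerodivisor on $N_0$ and $M\otimes_RN_0$ has finite length. Thus
\[
\chi^R(M,N_0/u'_cN_0)=\chi^R(M,N_0)-\chi^R(M,N_0)=0,
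\]
and so $\chi^R(M,N)=0$.
\end{proof}

For $c=2$, the modules of Proposition \ref{sharp} have dimension five over a ring of dimension ten, and their intersection multiplicity is zero. So Theorem \ref{thmA} fails in codimension two.

The dimension inequality holds in codimension one by Hochster's theorem, and Proposition \ref{sharp} rules it out in codimension at least three. In the remaining codimension, Theorem \ref{thmB} leaves the following undecided.

\begin{ques}\label{open}
Does Conjecture \ref{conj}(i) hold over every complete intersection of codimension two, without assumptions on gradings or tangent cones?
\end{ques}

\end{document}
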